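\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
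\newcommand{\N}{\mathrm N}\newcommand{\GL}{\mathrm{GL}}\newcommand{\As}{\mathrm{As}}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\begin{document}

\title{Ring class twists of $\GL_3$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_3$ over an imaginary quadratic
field. We evaluate, with a power saving, the first moment of $L(\frac12,\Pi\otimes\psi)$ over
ring class characters $\psi$ ordered by conductor. Neither self-duality nor the Ramanujan
conjecture is assumed. We deduce that every such $\Pi$ has infinitely many ring class twists
with non-zero central value, and that a conjugate symplectic $\Pi$ has infinitely many with a
simple central zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field and $\Pi$ a unitary cuspidal automorphic representation
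of $\GL_n(\A_K)$. As $\psi$ runs over the ring class characters of $K$, one expects
$L(s,\Pi\otimes\psi)$ to vanish at $s=\frac12$, as a rule, only to the order forced by its
functional equation. The basic results of this kind are those of Rohrlich \cite{Roh} for CM
elliptic curves ($n=1$) and of Cornut and Vatsal \cite{CV} for modular forms ($n=2$). In higher
rank, the non-vanishing of such twists is an input to the study of periods of motives \cite{Har}.

For conjugate self-dual $\Pi$, Jiang and Zhang \cite{JZ} conjectured that some character of
$\mathrm U(1)$ gives a non-zero central value, and proved this for $n\le4$ using Fourier
coefficients on unitary groups. They leave open the questions of restricting the ramification of
the character and of counting such characters. Central values in the self-dual setting, for
characters of prime power conductor, are also studied in the preprint \cite{VO}. To our
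knowledge, two problems have remained open for every $n\ge3$: to find a non-vanishing ring class
twist of an arbitrary $\Pi$, and to find a twist with a simple central zero when $\Pi$ is
conjugate symplectic. We solve both for $n=3$.

\subsection{Results}

From now on $n=3$. Let $D_K$, $\cO$ and $\chi_K$ be the discriminant, ring of integers and
quadratic character of $K$. Let $\fn$ be the conductor of $\Pi$ and $\omega$ its central
character. Fix a positive integer $q$ divisible by $2D_K$ and by $\fn$. There are a Dirichlet
character $\chi_\Pi$ modulo $q$ and a real number $\kappa$ such that
\[
 \omega(c\cO)=\chi_\Pi(c)\,c^{i\kappa}\qquad\text{for } c\ge1,\ (c,q)=1.
\]
Let $h(c)$ be the class number of the order $\Z+c\cO$. We write $\sum^\star_{\psi\,(c)}$ for a
sum over the ring class characters of conductor exactly $c$.

\begin{theorem}[First moment]\label{thm:moment}
Let $W$ be smooth and compactly supported on $(0,\infty)$. Put $\ell_\kappa(C)=C^{i\kappa}$ for
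$\kappa\neq0$, and $\ell_0(C)=\log C$. There are constants $A_1,A_2$ such that for $C\ge2$ and
$\eps>0$,
\[
 \sum_{(c,q)=1}\frac{W(c/C)}{h(c)}\sumstar_{\psi\,(c)}L(\tfrac12,\Pi\otimes\psi)
 =A_1C+A_2\,C\,\ell_\kappa(C)+O(C^{15/16+\eps}).
\]
We have $A_2=0$ unless $\chi_\Pi$ is principal. If $\Pi$ is tempered at all finite places, the
error term is $O(C^{3/4+\eps})$.
\end{theorem}

Proposition \ref{prop:moment} expresses the constants through the Asai $L$-function of $\Pi$. It
also allows a twist by $\psi(\fl)$ and treats the derivative.

The family has about $C^2$ members, of conductor about $C^6$. These are the proportions of the
sixth moment of Dirichlet $L$-functions \cite{CIS,CLMR}. For unrestricted Dirichlet twists over
$\Q$, first moments are known in degree three \cite{Luo,BL} and, for special moduli, in degree
four \cite{RY}. There the root numbers contain oscillating Gauss sums, whereas a ring class
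character has root number $1$.

\subsection{Applications}

\begin{theorem}[Non-vanishing of central values]\label{thm:values}
For every $\Pi$ and $q$ as above and all large $C$, there are $\gg_\eps C^{1-\eps}$ ring class
characters $\psi$, of conductor at most $C$ and prime to $q$, such that
$L(\frac12,\Pi\otimes\psi)\ne0$.
\end{theorem}

Twisting $\Pi$ by a fixed unitary Hecke character gives the same result at any point of the
critical line, and for any prescribed infinity type. By base change, the theorem also applies to
$L(s,\pi\times\theta_\psi)$, where $\pi$ is any unitary cuspidal representation of
$\GL_3(\A_\Q)$ and $\theta_\psi$ is the weight one form attached to $\psi$.

Let $\Pi^\sigma$ be the Galois conjugate of $\Pi$. In degree three, $\Pi$ is \emph{conjugate
symplectic} when $\Pi^\sigma\simeq\widetilde\Pi$ and $\omega|_{\A_\Q^\times}=\chi_K$. Examples
are the cuspidal standard base changes from $\mathrm U(3)$, twisted by a Hecke character that
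extends $\chi_K$.

\begin{theorem}[Simple central zeros]\label{thm:derivative}
Let $\Pi$ be conjugate symplectic. For all large $C$, there are $\gg_\eps C^{1-\eps}$ ring class
characters $\psi$, of conductor at most $C$ and prime to $q$, such that
$\operatorname{ord}_{s=1/2}L(s,\Pi\otimes\psi)=1$.
\end{theorem}

Behind these results is a divisor problem, whose simplest case we record. Let $\lambda(\fa)$ be
the coefficients of $L(s,\Pi)$ and $\tau$ the divisor function. For $\alpha\in\cO$ put
$y(\alpha)=2\Im(\alpha)/|D_K|^{1/2}\in\Z$.

\begin{theorem}[Divisors of the imaginary part]\label{thm:divisor}
For $U$ smooth and supported on $[\frac12,2]$ and $X\ge1$,
\[
 \sum_{\alpha\in\cO\smallsetminus\Z}\lambda(\alpha\cO)\,\tau(|y(\alpha)|)\,
 U\Big(\frac{\N\alpha}X\Big)\ll_\eps X^{3/4+\eps}.
\]
\end{theorem}

We do not obtain a positive proportion in Theorems \ref{thm:values} and \ref{thm:derivative},
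and the method does not reach $n\ge4$.

\subsection{Outline of the method}

\subsubsection{Reduction to smaller conductors}
The approximate functional equation has length $X=C^3$. Averaging over $\psi$ selects the
$\alpha$ with $c\mid y(\alpha)$, and the rational $\alpha$ give the main term. The rest is
essentially $X^{-1/2}$ times the sum in Theorem \ref{thm:divisor}, so we need an exponent below
$5/6$ there. As in the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS},
we pass to the complementary divisor when it is smaller. Only characters of conductor up to
$Q=X^{1/4}$ then remain.

\subsubsection{The large sieve}
The functional equation shortens the sum from $X$ to $Q^6/X=Q^2$, which is the number of
characters. At this length we need an optimal large sieve for ring class characters of all
conductors. We deduce one from Young's large sieve for rationals \cite{You}, and obtain the
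bound $X^{1/2}Q=X^{3/4}$.

\subsubsection{Two complications}
First, sieving for primitive characters introduces a variable $e$, which is coupled to the
complementary divisor and raises the conductor. The weight $1/h(c)$ makes the coefficient of $e$
as small as $e^{-2}$. We can then afford to merge the two variables and apply the large sieve to
their product. De Faveri \cite{dF} uses such a merging step after Poisson summation, for
characters of fixed order.

Second, without the Ramanujan conjecture, Rankin--Selberg theory gives poor control of $\lambda$
at inert primes. But all our characters agree at those primes. Their Euler factors can therefore
be taken out and estimated by means of the Asai $L$-function.

\section{Background}

\subsection{Conventions}
Implied constants may depend on $\eps$, $K$, $\Pi$, $q$, $W$ and a fixed integral ideal
$\fl\mid q^\infty$. The notation $\lesssim$ also suppresses the $\eps$-th power of the size
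parameters in play. The function $U$ is always smooth and supported on $[\frac12,2]$. Bounds
depend on $U$ linearly, through the sup norms of finitely many derivatives. A hat denotes the
Mellin transform. An integral ideal is \emph{primitive} if no rational prime divides it.

\subsection{Ring class characters}
The class group $G_c$ of $\Z+c\cO=\{\alpha\in\cO: c\mid y(\alpha)\}$ lies in an exact sequence
\[
 \cO^\times\to T_c\to G_c\to G_1\to1,\qquad T_c=(\cO/c\cO)^\times/(\Z/c\Z)^\times .
\]
Put $\varphi_K(c)=|T_c|=c\prod_{p\mid c}(1-\chi_K(p)/p)$ and $h_0=2h(1)/|\cO^\times|$, so that
$h(c)=h_0\varphi_K(c)$ for $c>1$. A character of conductor $c$ is extended by zero to ideals
not prime to $c$. For $\fa$ prime to $c$, orthogonality and M\"obius inversion give
\begin{equation}\label{eq:orth}
 \sumstar_{\psi\,(c)}\psi(\fa)=\frac{h_0}2\sum_{\alpha\cO=\fa}\ \sum_{d\mid(c,y(\alpha))}
 \mu(c/d)\varphi_K(d).
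\end{equation}
If $p\mid y(\alpha)$, then $\alpha$ is congruent modulo $p$ to a rational integer. Hence
\begin{equation}\label{eq:content}
 p\mid y(\alpha)\ \text{ and }\ p\mid\N\alpha\quad\Longrightarrow\quad p\mid\alpha .
\end{equation}

\subsection{The coefficients}
Let $a_1(\fp),a_2(\fp),a_3(\fp)$ be the local parameters of $\Pi$. Those of $\widetilde\Pi$ are
their complex conjugates. Define a completely multiplicative function by
$\beta(\fp)=\max(1,\max_j|a_j(\fp)|)$, and write $\beta(r)=\beta(r\cO)$. Then
$\lambda(\fa)\lesssim\beta(\fa)$.

By \cite[Theorem 1]{BB}, the exponent $5/14$ towards the Ramanujan conjecture holds on $\GL_3$
at every place. Thus $\beta(\fp)\le\N\fp^{\theta}$ with $\theta=5/14$. If $\Pi$ is tempered at
the finite places we take $\theta=0$.

At an unramified prime the $|a_j(\fp)|$ are $\beta(\fp),1,\beta(\fp)^{-1}$, so
$\beta(\fp)\le|\lambda(\fp)|+2$. The convergence of
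$\sum_\fp|\lambda(\fp)|^2\N\fp^{-1-\eps}$ therefore gives
\begin{equation}\label{eq:RS}
 \sum_{\N\fa\le x}\beta(\fa)^2\lesssim x,\qquad
 \sum_{r\le x}\beta(r)\lesssim x^{3/2},\qquad
 \sum_{\substack{r\le x\\ p\mid r\Rightarrow p\text{ split}}}\beta(r)\lesssim x .
\end{equation}
The second bound follows from the first by Cauchy--Schwarz. The third uses
$\beta(p)\le\beta(\fp)^2+\beta(\bar\fp)^2$.

\subsection{The Asai $L$-function}\label{sec:asai}
Let $L^q(z,\As\,\Pi)=\prod_{p\nmid q}L_p(z)$, where $L_p(z)^{-1}$ equals
\[
 \prod_{i,j}\big(1-a_i(\fp)a_j(\bar\fp)p^{-z}\big)\qquad\text{or}\qquad
 \prod_j\big(1-a_j(p)p^{-z}\big)\prod_{i<j}\big(1-a_i(p)a_j(p)p^{-2z}\big)
\]
according as $p$ is split or inert. We use the following facts, for $\Pi$ and for its unitary
twists \cite{Fli,FZ,GeS,GrS,Sha}.
\begin{itemize}
\item The function $L^q(z,\As\,\Pi)$ is meromorphic, of polynomial growth in vertical strips,
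and has no zero on $\Re z=1$.
\item Its only possible pole in $\Re z>\frac12$ is a simple one at $z=1+i\kappa/3$.
\item A pole at $z=1$ requires $\Pi^\sigma\simeq\widetilde\Pi$ and $\omega|_{\A_\Q^\times}=1$.
\end{itemize}

Put $D_p(z)=\sum_{k\ge0}\lambda(p^k\cO)p^{-kz}$ and let $\Re z>\frac12+\theta$. Then
$D_p(z)/L_p(z)-1$ is $O(\beta(p)^2p^{-2\Re z})$ for split $p$, and $O(\beta(p)p^{-2\Re z})$
for inert $p$. By $\beta(p)\le p^{2\theta}$ and \eqref{eq:RS},
\begin{equation}\label{eq:asai}
 \sum_{p\nmid q}\big|D_p(z)/L_p(z)-1\big|\ll1\qquad\text{for }\Re z\ge\tfrac12+\theta+\eps .
\end{equation}
Let $\fk$ be an integral ideal. Bounding the Euler factors at $p\mid q\N\fk$ trivially, we see
that $\sum_r\lambda(r\fk)r^{-z}$ continues to $\Re z\ge1+\eps$ and is
$\lesssim\beta(\fk)|z|^{O(1)}$ there. Hence
\begin{equation}\label{eq:rational}
 \sum_{r\ge1}\lambda(r\fk)U(r^2/X)\lesssim\beta(\fk)X^{1/2}.
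\end{equation}

\subsection{The functional equation}
Let $\psi$ have conductor $c$ prime to $q$. As a Hecke character it has conductor $c\cO$. Its
root number is $1$, since the representation induced from it is orthogonal \cite{FQ}. Put
$A=(|D_K|^3\N\fn)^{1/2}$ and
\[
 \Lambda(s,\Pi\otimes\psi)=(Ac^3)^{s-1/2}\,\frac{L_\infty(s,\Pi)}{L_\infty(\frac12,\Pi)}\,
 L(s,\Pi\otimes\psi).
\]
The formula for the root number of a twist of coprime conductor (see \cite{BR}) gives
\begin{equation}\label{eq:FE}
 \Lambda(s,\Pi\otimes\psi)=\epsilon_0\,\chi_\Pi(c)c^{i\kappa}\,\psi(\fn)\,
 \Lambda(1-s,\widetilde\Pi\otimes\bar\psi),
\end{equation}
where $\epsilon_0$ has modulus $1$ and depends only on $\Pi$.

\section{A large sieve for ring class characters}

Young \cite[Theorem 1.3]{You} proved that for arbitrary complex numbers $b(u/v)$,
\begin{equation}\label{eq:young}
 \sum_{f\le R}\ \sumstar_{\chi\bmod f}\Big|\sum_{|uv|\le M}b(u/v)\chi(u)\bar\chi(v)\Big|^2
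 \ll(R^2+M)^{1+\eps}\sum|b(u/v)|^2 .
\end{equation}
Here $u/v$ runs over non-zero rationals in lowest terms, and $\chi$ over primitive Dirichlet
characters. We transfer this bound to $K$ by way of the projective line.

\begin{lemma}[Large sieve]\label{lem:sieve}
If $b$ is supported on primitive ideals of norm at most $M$, then
\[
 \sum_{c\le R}\ \sumstar_{\psi\,(c)}\Big|\sum_\fa b(\fa)\psi(\fa)\Big|^2
 \lesssim(R^2+M)\sum_\fa|b(\fa)|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $b$ is supported on one ideal class. Fix an ideal
$\fc=\Z\omega_1+\Z\omega_2$ in the inverse class. For each $\fa$, choose a generator
$x\omega_1+y\omega_2$ of $\fa\fc$. Then $(x,y)=1$ and $|x|,|y|\ll M^{1/2}$. The $O(1)$ terms
with $xy=0$ are estimated trivially.

The function $F_\psi(\alpha)=\psi(\alpha\fc^{-1})$ on $\fc$ is periodic modulo $c\fc$ and
invariant under $(\Z/c\Z)^\times$. It thus defines a function on $\PP^1(\Z/c\Z)$, bounded by
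$1$, on which $T_c$ acts through $\psi|_{T_c}$. Each character of $T_c$ comes from at most
$h(1)$ characters $\psi$. If $d$ is a proper divisor of $c$, then $\psi$ is non-trivial on
$\ker(T_c\to T_d)$. So $F_\psi$ is orthogonal to every function that factors through
$\PP^1(\Z/d\Z)$.

Put $P(d)=|\PP^1(\Z/d\Z)|$ and $\Delta=xy'-x'y$. For the uniform probability measure, the
projection onto the orthogonal complement of all these functions has kernel
\[
 \mathcal K_c(\Delta)=\prod_{p^j\|c}\big(P(p^j)\one_{p^j\mid\Delta}
 -P(p^{j-1})\one_{p^{j-1}\mid\Delta}\big).
\]
By Bessel's inequality, the sum over $\psi$ is at most
$h(1)\sum_{\fa,\fa'}b(\fa)\overline{b(\fa')}\mathcal K_c(\Delta)$.

This form is positive semi-definite. At the cost of a factor $c^\eps$, we may therefore split
$b$ according to $c_1=(c,x)$ and $c_2=(c,y)$. Write $c=c_1c_2c_3$, $x=c_1u$ and $y=c_2v$. Then
$(uv,c_3)=1$ and $\Delta=c_1c_2(uv'-u'v)$.

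Suppose that $p^j\|c$ and $p^l\|c_3$, and expand the $p$-factor of $\mathcal K_c$ in the
functions $\chi(uv')\bar\chi(u'v)$ with $\chi$ modulo $p^l$. If $l=0$, the factor is a constant
at most $2p^j$. If $l\ge1$, the coefficient is $P(p^j)/\varphi(p^l)\le3p^{j-l}$ for primitive
$\chi$. For imprimitive $\chi$ it is
\[
 P(p^j)/\varphi(p^l)-P(p^{j-1})/\varphi(p^{l-1}),
\]
which vanishes for $l\ge2$ and lies in $[0,4p^{j-2}]$ for $l=1$. So a character modulo
$c_3=ef$ of conductor $f$ has coefficient $\lesssim c_1c_2/e$. The left side of the lemma is
therefore
\[
 \lesssim\sum_{c_1c_2e\le R}\frac{c_1c_2}e\sum_{f\le R/c_1c_2}\ \sumstar_{\chi\bmod f}
 \Big|\sum_{\substack{x=c_1u,\ y=c_2v\\(u,c_2e)=(v,c_1e)=1}}b(\fa)\chi(u)\bar\chi(v)\Big|^2 .
\]
Here $|uv|\ll M/c_1c_2$. By \eqref{eq:young} this is
$\lesssim(R^2+M)\sum_{c_1,c_2}\sum_{c_1\mid x,\,c_2\mid y}|b(\fa)|^2$, and the divisor bound
finishes the proof.
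\end{proof}

\section{Application of the functional equation}

In this section and the next, $\chi$ is either a Dirichlet character modulo $q$ or the constant
function $1$. Let $k\in\Z$. Consider the primitive Hecke characters $\eta$ such that
\begin{itemize}
\item $\eta(\gamma\cO)=(\gamma/|\gamma|)^k$ for $\gamma\equiv1$ modulo the conductor, and
\item $\eta(p\cO)=\chi(p)$ for almost all $p$.
\end{itemize}
We place $\eta$ in $\cH(n)$ if $n$ is the least positive integer for which the conductor divides
$qn$. If $p\mid n$ and $p\nmid q$, then $\eta$ is trivial on $\Z_p^\times$, so it is ramified at
every prime above $p$. All bounds below are uniform in $k$.

For $M$ a power of $2$, let
$A_M(s,\eta)=\sum_{M\le\N\fa<2M}\lambda(\fa)\eta(\fa)\N\fa^{-s}$, where $\fa$ is composed of
split primes not dividing $q$. For $\Re s>1$, define $H_\eta$ by
\begin{equation}\label{eq:factor}
 L(s,\Pi\otimes\eta)=H_\eta(s)\sum_MA_M(s,\eta).
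\end{equation}

\begin{lemma}[Removing the inert primes]\label{lem:inert}
Let $\sigma=\Re s\in[\frac12+\eps,2]$. For $\eta\in\cH(n)$, the function $H_\eta$ continues
holomorphically to this strip, and $H_\eta(s)\ll n^\eps|s|^{O(1)}$. Moreover
$\sum_{n\le R}|\cH(n)|\lesssim R^2$ and
\[
 \Big(\sum_{n\le R}\sum_{\eta\in\cH(n)}|A_M(s,\eta)|^2\Big)^{1/2}
 \lesssim M^{1/2-\sigma}(R+M^{1/2}).
\]
\end{lemma}

\begin{proof}
The sets $\cH(n)$ are empty unless $\chi(-1)=(-1)^k$. The units inject into
$(\cO/q\cO)^\times$ and meet $(\Z/q\Z)^\times$ in $\{\pm1\}$. So the same parity condition
ensures that $\cH(1)$ contains some character $\xi$. Every $\eta\in\cH(n)$ is then $\xi\psi$,
with $\psi$ a ring class character of conductor dividing $qn$. This gives the count.

In $A_M$, write $\fa=r\fb$ with $\fb$ primitive. By Minkowski's inequality and Lemma
\ref{lem:sieve}, the norm in question is
\[
 \lesssim(R+M^{1/2})M^{-\sigma}\sum_r\beta(r)\Big(\sum_{\N\fb\le2M/r^2}\beta(\fb)^2\Big)^{1/2}.
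\]
Only split primes divide $r$, so \eqref{eq:RS} gives the stated bound.

Finally, $H_\eta(s)$ consists of the Euler factors at $\fp\mid q$, which are bounded, and of
$\prod_j(1-a_j(p)\chi(p)p^{-2s})^{-1}$ for inert $p\nmid qn$. Restoring the inert $p\mid n$
costs $O(n^\eps)$. The full inert product differs from $L^q(2s,\As(\Pi\otimes\xi))$ by the split
factors and the factors with $i<j$. Both of these products converge absolutely for
$\sigma>\frac12$, by \eqref{eq:RS}. This Asai $L$-function depends only on $\chi$, so the bound
for $H_\eta$ follows from Section \ref{sec:asai}.
\end{proof}

\begin{lemma}[Smooth sums]\label{lem:smooth}
Let $S(\eta,X)=\frac1{2\pi i}\int_{(2)}\widehat U(s)L(s,\Pi\otimes\eta)X^s\,ds$. For $X>0$,
$R\ge1$ and $Q=R(1+|k|)$,
\[
 \sum_{n\le R}\frac1n\sum_{\eta\in\cH(n)}|S(\eta,X)|\lesssim X^{1/2}Q+\min(X,Q^3).
\]
\end{lemma}

\begin{proof}
We may assume that $X\ge\frac12$ and restrict to $R/2<n\le R$. Insert \eqref{eq:factor}. Move
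the contour to $\sigma=\frac12+\eps$ for $M\le X$, and leave it in place for $M>X$.
Cauchy--Schwarz and Lemma \ref{lem:inert} give the bound $X^{1/2}(R+X^{1/2})$.

Alternatively, use that $L(s,\Pi\otimes\eta)$ is entire. Its functional equation gives
\[
 S(\eta,X)=\frac1{2\pi i}\int_{(2)}\widehat U(1-s)X^{1-s}\gamma_\eta(s)
 L(s,\widetilde\Pi\otimes\bar\eta)\,ds ,
\]
where $\gamma_\eta$ is holomorphic for $\sigma\ge\frac12$. The conductor of $\Pi\otimes\eta$ has
norm $O(R^6)$, and the three complex gamma factors have shifts $O(1+|k|)$. Stirling's formula
gives $\gamma_\eta(s)\ll(Q|s|)^{6\sigma-3}$ for $\frac12\le\sigma\le2$.

Now apply \eqref{eq:factor} and Lemma \ref{lem:inert} to $\widetilde\Pi\otimes\bar\eta$. The
piece of length $M$ contributes
\[
 \lesssim X^{1/2}\Big(\frac{Q^6}{XM}\Big)^{\sigma-1/2}(R+M^{1/2}).
\]
Take $\sigma=\frac12+\eps$ for $M\le Q^6/X$, and $\sigma=2$ otherwise. The total is
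$\lesssim X^{1/2}R+Q^3$.
\end{proof}

For an integer $f\ge1$ and an integral ideal $\ff$, set
\[
 \Sigma_m(k,\chi)=\sum_{\substack{\alpha\in\fl\ff\\ m\mid y(\alpha)}}
 \lambda(f\alpha\fl^{-1})\,\chi\Big(\frac{y(\alpha)}m\Big)\Big(\frac\alpha{|\alpha|}\Big)^k
 U\Big(\frac{\N\alpha}X\Big).
\]

\begin{lemma}[Sums over orders]\label{lem:orders}
For $0\le\nu\le\frac14$ and $Q=R(1+|k|)$,
\[
 \sum_{m\le R}|\Sigma_m(k,\chi)|\lesssim\frac{\beta(f\ff)}{\N\ff^{\nu}}
 \big(X^{1/2}Q+X^\nu Q^{3-3\nu}\big).
\]
\end{lemma}

\begin{proof}
Let $g$ be the largest divisor of $m$ that divides $\alpha$, and write $m=gm'$ and
$\alpha=g\alpha'$. Then $m'\mid y(\alpha')$, and by \eqref{eq:content} the maximality of $g$
means that $\alpha'$ is prime to $m'$. Sort further by the ideal $\fq=(\alpha',q)$, which is
prime to $m'$. Then $\alpha'\cO=\fq\fb$, with $\fb$ prime to $\fm=qm'\fq^{-1}$. For such $\fb$
put
\[
 F(\fb)=\sum_{\substack{\alpha'\cO=\fq\fb\\ m'\mid y(\alpha')}}
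 \chi\Big(\frac{y(\alpha')}{m'}\Big)\Big(\frac{\alpha'}{|\alpha'|}\Big)^k .
\]

Apart from its last factor, the summand depends only on $\alpha'$ modulo $qm'$. Hence
$F(\gamma\fb)=(\gamma/|\gamma|)^kF(\fb)$ whenever $\gamma\equiv1\pmod{^*\fm}$ and $\gamma\fb$ is
integral. Also $F(r\fb)=\chi(r)F(\fb)$ for positive integers $r$ prime to $qm'$. So $F$ is a
linear combination of characters $\eta$ modulo $\fm$, each induced by some $\eta^*\in\cH(n)$
with $m'=nj$. The function $F$ is bounded and supported on one class of $G_{m'}$. Its
coefficients are therefore $\ll1/h(m')\lesssim1/nj$.

Let $\fg$ be the least common multiple of $\fl\ff$ and $g\fq$, and put $\fk=f\fg\fl^{-1}$. Then
\[
 \N\fg\ge\max(\N\ff,g^2),\qquad\beta(\fk)\ll\beta(f\ff)\beta(g).
\]
Write $\alpha\cO=\fg\fa$. Up to a factor of modulus at most $1$, the character $\eta$ gives the
sum $\sum_\fa\lambda(\fk\fa)\eta(\fa)U(\N(\fg\fa)/X)$. We claim that
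\begin{equation}\label{eq:euler}
 \sum_\fa\frac{\lambda(\fk\fa)\eta(\fa)}{\N\fa^s}
 =L(s,\Pi\otimes\eta^*)\sum_{\fe\mid(qj\fk)^3}\frac{b_\eta(\fe)}{\N\fe^s},
 \qquad b_\eta(\fe)\lesssim\beta(\fk)\beta(j).
\end{equation}

To see this, let $\fp^i\|\fk$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of the
$a_l(\fp)$, which are all $O(\beta(\fp))$. If $\fp\nmid\fm$, put $t=\eta(\fp)\N\fp^{-s}$. By the
recurrence for $\lambda(\fp^i)$, the quotient of the two Euler factors at $\fp$ is
\[
 \lambda(\fp^i)+\big(e_3\lambda(\fp^{i-2})-e_2\lambda(\fp^{i-1})\big)t
 +e_3\lambda(\fp^{i-1})t^2 ,
\]
where $\lambda$ vanishes at negative powers. The coefficients are $O((i+1)^2\beta(\fp)^i)$. If
$\fp\mid\fm$, the quotient is $\lambda(\fp^i)L_\fp(s,\Pi\otimes\eta^*)^{-1}$. The last factor
has coefficients $O(\beta(\fp))$, and it equals $1$ unless $\fp\mid qj$. This proves
\eqref{eq:euler}.

The sum attached to $\eta$ is thus $\sum_\fe b_\eta(\fe)S(\eta^*,X/\N(\fg\fe))$. For fixed
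$g,j,\fq,\fe$, apply Lemma \ref{lem:smooth} with $R/gj$ in place of $R$. Use
$\N\fg^{1/2}\ge\N\ff^{1/4}g^{1/2}$ in the first term and $\min(x,y)\le x^\nu y^{1-\nu}$ in the
second. We obtain
\[
 \sum_{m\le R}|\Sigma_m(k,\chi)|\lesssim\beta(f\ff)\sum_{gj\le R}\frac{\beta(g)\beta(j)}{j}
 \Big(\frac{X^{1/2}Q}{\N\ff^{1/4}g^{3/2}j}+\frac{X^\nu Q^{3-3\nu}}{\N\ff^\nu(gj)^{9/4}}\Big).
\]
The second bound in \eqref{eq:RS} completes the proof.
\end{proof}

\section{Switching divisors}

\begin{prop}[Divisor sums]\label{prop:divisor}
Let $0\le\nu\le\frac14$ and $0\le\Re w\le3$, and let $\rho(e)\lesssim e^{-2}$ be any sequence.
Then
\[
 \sum_{\alpha\in\fl\ff\smallsetminus\Z}\lambda(f\alpha\fl^{-1})U\Big(\frac{\N\alpha}X\Big)
 \sum_{ed\mid y(\alpha)}\frac{\rho(e)\chi(d)}{d^w}
 \lesssim(1+|w|)^{O(1)}\frac{\beta(f\ff)}{\N\ff^\nu}X^{(3+\nu)/4}.
\]
\end{prop}

\begin{proof}
We may assume that $X\ge\frac12$, and we suppress powers of $1+|w|$. Only $e\ll X^{1/2}$ occur.
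Put $Z_e=X^{1/4}e^{-1/2}\gg1$. Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. We split the sum using the weights $V(d/Z_e)$ and $1-V(d/Z_e)$.

\emph{Small divisors.} We first restore the terms with $\alpha\in\Z$. These are the multiples
of the least positive integer $r_0$ in $\fl\ff$. Since $\beta(\fa)\le\N\fa^{1/2}$, we have
$\beta(r_0)/r_0\le\beta(\ff)\N\ff^{-1/2}$. By \eqref{eq:rational}, the added terms contribute
\[
 \lesssim\beta(f\ff)\N\ff^{-1/2}X^{1/2}\sum_e|\rho(e)|Z_e
 \lesssim\beta(f\ff)\N\ff^{-1/2}X^{3/4}.
\]
Now merge $e$ and $d$ into $m=ed$. Since $m\le2e^{1/2}X^{1/4}$, we have
$e^{-2}\ll(1+m/X^{1/4})^{-4}$. By the divisor bound, the completed sum is
\begin{equation}\label{eq:small}
 \lesssim\sum_m\Big(1+\frac m{X^{1/4}}\Big)^{-4}|\Sigma_m(0,1)| .
\end{equation}

\emph{Large divisors.} Write $|y(\alpha)|=edr$, and merge $e$ and $r$ into $m=er$. Then
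\[
 \frac{\chi(d)}{d^w}\Big(1-V\Big(\frac d{Z_e}\Big)\Big)
 =Z_e^{-w}\chi\Big(\frac{y(\alpha)}m\Big)\Omega\Big(\frac{y(\alpha)}{mZ_e}\Big),
 \qquad\Omega(z)=\chi(\operatorname{sgn}z)\frac{1-V(|z|)}{|z|^w}.
\]
The function $\Omega$ is smooth on $\R$, vanishes on $[-1,1]$, and satisfies
$\Omega^{(j)}(z)\ll(1+|z|)^{-j}$. In particular, the condition $\alpha\notin\Z$ is now automatic.

Write $\alpha=(Xx)^{1/2}\exp(i\phi)$. The argument of $\Omega$ is $Tx^{1/2}\sin\phi$ with
$T\asymp e^{1/2}X^{1/4}/m$, and we may assume $T\gg1$. For $j\ge1$ and $x\asymp1$, the $j$-th
derivative of $\Omega(Tx^{1/2}\sin\phi)$ in $\phi$ has $L^1$ norm $\ll T^{j-1}\log(2+T)$. This
remains true after applying powers of $x\,\partial_x$. Multiply by a fixed cutoff in $x$ and use
Fourier and Mellin inversion. For $x\in[\frac12,2]$ we get
\[
 \Omega(Tx^{1/2}\sin\phi)=\sum_k\int_\R c(k,t)\,x^{it}\exp(ik\phi)\,dt,\qquad
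 c(k,t)\lesssim\frac{(1+|t|)^{-B}}{1+|k|}\Big(1+\frac{1+|k|}T\Big)^{-4}
\]
for every $B$. Moreover
\[
 \frac1{e^2}\Big(1+\frac{1+|k|}T\Big)^{-4}\ll\Big(1+\frac{m(1+|k|)}{X^{1/4}}\Big)^{-4}.
\]
So the large divisors contribute
\begin{equation}\label{eq:large}
 \lesssim\int_\R\sum_k\frac1{1+|k|}\sum_m\Big(1+\frac{m(1+|k|)}{X^{1/4}}\Big)^{-4}
 |\Sigma_m(k,\chi)|\,\frac{dt}{(1+|t|)^B},
\end{equation}
where $\Sigma_m$ is formed with the test function $U(x)x^{it}$.

Apply Lemma \ref{lem:orders} to dyadic ranges of $m$ in \eqref{eq:small} and \eqref{eq:large}.
Its bound grows at most like $Q^{3+\eps}$, so the range $Q\asymp X^{1/4}$ dominates. This gives
the proposition.
\end{proof}

Theorem \ref{thm:divisor} is the case $\nu=w=0$, $\chi=1$, $f=1$, $\fl=\ff=\cO$ and
$\rho(e)=\one_{e=1}$.

\section{The first moment}

From now on $\nu=\frac14$, except that $\nu=0$ if $\Pi$ is tempered at the finite places. In
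both cases $\sum_{r\le x}\beta(r)\lesssim x^{1+2\nu}$. Put $\delta=(1-3\nu)/12$. For a Dirichlet
character $\chi$ modulo $q$ and $\Re s,\Re w>1$, define
\[
 Z_\Pi(s,w;\chi,\fl)=\sum_{c\ge1}\frac{\chi(c)}{h_0\varphi_K(c)c^w}
 \sumstar_{\psi\,(c)}\psi(\fl)L(s,\Pi\otimes\psi).
\]
Let $B_{\Pi,\fl}(s)=\sum\lambda(\fa)\N\fa^{-s}$, summed over the $\fa\mid q^\infty$ for which
$\fa\fl$ is generated by a rational integer. This series converges absolutely for
$\Re s>\theta$.

\begin{lemma}[Continuation]\label{lem:Z}
We have
\[
 Z_\Pi(s,w;\chi,\fl)=B_{\Pi,\fl}(s)L(w,\chi)L^q(2s,\As\,\Pi)E_\Pi(s,w)+Z_1(s,w).
\]
Here $E_\Pi$ is an Euler product over $p\nmid q$, absolutely convergent and bounded for
$\Re s\ge\frac12-\delta$ and $\Re w\ge\frac34$. The function $Z_1$ is holomorphic, with
polynomial growth, for $\Re s>(3+\nu)/4$ and $0<\Re w<3$.
\end{lemma}

\begin{proof}
For $p\nmid q$, put $t=\chi(p)p^{-w}$, $n_p=p-\chi_K(p)$ and $\sigma_v=1+t+\dots+t^v$, with
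$\sigma_{-1}=0$. Apply \eqref{eq:orth} and sum over $c$ one prime at a time. This gives
\[
 Z_\Pi=\frac12\sum_{0\ne\alpha\in\fl}\frac{\lambda(\alpha\fl^{-1})}{\N(\alpha\fl^{-1})^s}
 \prod_{p\nmid q}\Phi_p(\alpha),\qquad
 \Phi_p(\alpha)=\begin{cases}1&\text{if }p\mid\N\alpha,\\
 (1-\frac tp)\sigma_v+\frac tp-\frac t{n_p}&\text{otherwise},\end{cases}
\]
where $v=v_p(y(\alpha))\le\infty$.

\emph{Rational $\alpha$.} These terms sum to $B_{\Pi,\fl}(s)$ times
\[
 \prod_{p\nmid q}\Big(\frac{1-t/p}{1-t}+\frac tp-\frac t{n_p}+D_p(2s)-1\Big).
\]
Multiplying the $p$-factor by $(1-t)/L_p(2s)$ gives
\[
 D_p(2s)/L_p(2s)+O\big(p^{-1-\Re w}+\beta(p)p^{-\Re(w+2s)}\big).
\]
In the stated region we have $\Re(2s)>\frac12+\theta$ and $\Re(w+2s)>\frac32$. So
\eqref{eq:asai} and \eqref{eq:RS} give the assertion about $E_\Pi$.

\emph{The other $\alpha$.} These terms define $Z_1$. Let $\Re w\ge\eps$ and $u_p=1-t/n_p$. Then
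$|u_p|\ge\frac12$, and $\prod_pu_p$ converges absolutely. We have the identity
\[
 \Phi_p(\alpha)/u_p=\big(1+\gamma_p\one_{p\mid\N\alpha}\big)\sigma_v
 +\big(\rho_p+\rho_p'\one_{p\mid\alpha}\big)\sigma_{v-1},
\]
where
\[
 \gamma_p=\frac1{u_p}-1\ll\frac1p,\qquad
 \rho_p=\frac{t^2}{u_p}\Big(\frac1{n_p}-\frac1p\Big)\ll\frac1{p^2},\qquad
 \rho'_p=-\frac t{u_p}-\rho_p\ll1 .
\]
If $p\nmid\N\alpha$ or $p\mid\alpha$, it follows from $\sigma_v-t\sigma_{v-1}=1$. In the
remaining case $v=0$ by \eqref{eq:content}, and it is clear.

The function $\one_{p\mid\N\alpha}$ equals $\one_{p\mid\alpha}$ for inert $p$, and
$\one_{\fp\mid\alpha}+\one_{\bar\fp\mid\alpha}-\one_{p\mid\alpha}$ for split $p$. Multiplying
out gives
\[
 \prod_{p\nmid q}\frac{\Phi_p(\alpha)}{u_p}=\sum_{f\ff\mid\alpha}\rho'(f)\gamma(\ff)
 \sum_{ed\mid y(\alpha/f)}\frac{\rho(e)\chi(d)}{d^w},
\]
with $e$, $f$, $\N\ff$ and $q$ pairwise coprime. Here $\rho(e)\lesssim e^{-2}$ and
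$\rho'(f)\lesssim1$. If $\ff=r\fb$ with $\fb$ primitive, then $\gamma(\ff)\lesssim1/(r\N\fb)$.

Localize to $\N\alpha\asymp X$ with a smooth dyadic partition of unity. Apply Proposition
\ref{prop:divisor} to $\alpha/f$, with $X/f^2$ in place of $X$. The coprimality conditions on
$e$ are absorbed into $\rho$. Up to powers of $|s|$ and $1+|w|$, this piece of $Z_1$ is
\[
 \lesssim X^{(3+\nu)/4-\Re s}\sum_{f\ll X}\frac{\beta(f)}{f^{3/2}}
 \sum_{r\ll X}\frac{\beta(r)}{r^{1+2\nu}}\sum_{\N\fb\ll X}\frac{\beta(\fb)}{\N\fb}
 \lesssim X^{(3+\nu)/4-\Re s}.
\]
So the sum over dyadic $X$ converges in the stated region.
\end{proof}

For $j\in\{-1,0,1\}$, with the convention $\Lambda^{(-1)}=0$, put
\[
 \cM_j(\fl)=\sum_{(c,q)=1}\frac{W(c/C)}{h(c)}\sumstar_{\psi\,(c)}\psi(\fl)\,
 \Lambda^{(j)}(\tfrac12,\Pi\otimes\psi).
\]
Let $G(u)=1$ if $\kappa=0$, and $G(u)=1+36u^2/\kappa^2$ otherwise. Put
$G_\Pi(u)=G(u)A^uL_\infty(\frac12+u,\Pi)/L_\infty(\frac12,\Pi)$. Let $\chi_0$ be the principal
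character modulo $q$. With $E_\Pi$ formed using $\chi_0$, define
\[
 \cR_j(\Pi,\fl,t)=\frac{\varphi(q)}q\operatorname*{Res}_{u=0}
 \frac{G_\Pi(u)}{u^{j+1}}B_{\Pi,\fl}(\tfrac12+u)L^q(1+2u,\As\,\Pi)E_\Pi(\tfrac12+u,1)
 \widehat W(1+3u+it)C^{1+3u+it}.
\]

\begin{prop}[Twisted first moment]\label{prop:moment}
For $j\in\{-1,0,1\}$ and $C\ge2$,
\[
 \cM_j(\fl)=\cR_j(\Pi,\fl,0)+(-1)^j\epsilon_0\one_{\chi_\Pi=\chi_0}\,
 \cR_j(\widetilde\Pi,\overline{\fl\fn},\kappa)+O(C^{3(1+\nu)/4+\eps}).
\]
\end{prop}

\begin{proof}
We may take $C$ so large that $c=1$ does not occur. The residue of
$\Lambda(\frac12+u,\Pi\otimes\psi)G(u)u^{-j-1}$ at $u=0$ is
$\Lambda^{(j)}(\frac12,\Pi\otimes\psi)$. By \eqref{eq:FE}, it equals
\begin{equation}\label{eq:AFE}
 \frac1{2\pi i}\int_{(1)}\Big(\Lambda(\tfrac12+u,\Pi\otimes\psi)
 +(-1)^j\epsilon_0\chi_\Pi(c)c^{i\kappa}\psi(\fn)
 \Lambda(\tfrac12+u,\widetilde\Pi\otimes\bar\psi)\Big)\frac{G(u)}{u^{j+1}}\,du .
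\end{equation}
By Mellin inversion, the first term contributes
\[
 \frac1{(2\pi i)^2}\int_{(1)}\int_{(2)}\frac{G_\Pi(u)}{u^{j+1}}
 Z_\Pi(\tfrac12+u,w;\chi_0,\fl)\widehat W(w+3u)C^{w+3u}\,dw\,du .
\]
Insert Lemma \ref{lem:Z}. For $Z_1$, move to $\Re u=(1+\nu)/4+\eps$ and $\Re w=\eps$. This gives
the stated error term.

For the other part, move to $\Re u=\eps$ and then to $\Re w=\frac34$. We cross the pole of
$L(w,\chi_0)$, and the new integral is $O(C^{3/4+\eps})$. In the residue, move to
$\Re u=-\delta$. The gamma factors have no poles on the way, since $\frac12-\delta>\frac5{14}$.
If $\kappa\ne0$, the possible Asai pole at $u=i\kappa/6$ is cancelled by $G$. We obtain
$\cR_j(\Pi,\fl,0)+O(C^{1-3\delta})$, and $1-3\delta=3(1+\nu)/4$.

In the second term of \eqref{eq:AFE}, replace $\psi$ by $\bar\psi$ and use
$\bar\psi(\fa)=\psi(\bar\fa)$. We get the same integral with $G_{\widetilde\Pi}$ and
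$Z_{\widetilde\Pi}(\frac12+u,w;\chi_\Pi,\overline{\fl\fn})$, and with $w+3u+i\kappa$ in place of
$w+3u$. It is treated in the same way. The pole at $w=1$ occurs only if $\chi_\Pi=\chi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Take $j=0$ and $\fl=\cO$. The poles at $u=0$ are at most double. By Section \ref{sec:asai}, they
can be double only if $\kappa=0$ and $\chi_\Pi=\chi_0$.
\end{proof}

\section{Consequences for non-vanishing}

\begin{lemma}[Counting non-zero values]\label{lem:count}
Let $j\in\{0,1\}$. If $|\cM_j(\fl)|\gg C$, then $\Lambda^{(j)}(\frac12,\Pi\otimes\psi)\neq0$ for
$\gg C^{1-\eps}$ of the characters $\psi$ occurring in $\cM_j(\fl)$.
\end{lemma}

\begin{proof}
These characters lie in the sets $\cH(c)$ with $k=0$ and $\chi=1$. Insert \eqref{eq:factor} into
\eqref{eq:AFE}. Integrate on $\Re u=\eps$ for $M\le C^3$, and on $\Re u=1$ otherwise. Lemma
\ref{lem:inert} gives
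\[
 \sum_{\substack{c\asymp C\\(c,q)=1}}\ \sumstar_{\psi\,(c)}
 |\Lambda^{(j)}(\tfrac12,\Pi\otimes\psi)|^2\lesssim C^3 .
\]
Since $h(c)\gg c^{1-\eps}$, the claim follows from Cauchy--Schwarz.
\end{proof}

It remains to find a non-zero main term. Let $r\in\{0,1\}$ be the order of the pole of
$L^q(z,\As\,\Pi)$ at $z=1$, and put
\[
 \cA=\frac{\varphi(q)}q\,E_\Pi(\tfrac12,1)\lim_{u\to0}u^rL^q(1+2u,\As\,\Pi).
\]
The factors of $E_\Pi(\frac12,1)$ do not depend on $q$, and only finitely many can vanish. We
may enlarge $q$, so we assume that $\cA\ne0$. The corresponding constant for $\widetilde\Pi$ is
$\bar\cA$.

Let $\cT$ be the compact group of unitary characters of the fractional ideals supported on $q$
that are trivial on those generated by rational numbers. Give it the Haar probability measure.
Every character of $\cT$ has the form $z\mapsto z(\fl)$ with $\fl\mid q^\infty$ integral. The
function
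\[
 F(z)=\cA\prod_{\fp\mid q}\prod_{i=1}^3\big(1-a_i(\fp)z(\fp)\N\fp^{-1/2}\big)^{-1}
\]
is continuous and nowhere zero on $\cT$. By orthogonality,
\[
 \cA B_{\Pi,\fl}(\tfrac12)=\int_\cT z(\fl)F(z)\,dz,\qquad
 \bar\cA B_{\widetilde\Pi,\overline{\fl\fn}}(\tfrac12)=\int_\cT z(\fl\fn)\overline{F(z)}\,dz .
\]
In particular, $B_{\Pi,\fl}(\frac12)\ne0$ for some $\fl$. Below, $W$ is supported in $(0,1)$ and
satisfies $\widehat W(1)=1$.

\begin{proof}[Proof of Theorem \ref{thm:values}]
Suppose first that $\omega|_{\A_\Q^\times}\ne1$. Then $r=0$, and either $\chi_\Pi\ne\chi_0$ or
$\kappa\neq0$. If $\kappa\ne0$, choose $W$ so that also $\widehat W(1+i\kappa)=0$. The second
main term in Proposition \ref{prop:moment} disappears, so
$\cM_0(\fl)=\cA B_{\Pi,\fl}(\frac12)C+o(C)$. Lemma \ref{lem:count} applies for a suitable $\fl$.

Now suppose that $\omega|_{\A_\Q^\times}=1$. For $j+r\in\{0,1\}$, Proposition \ref{prop:moment}
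gives
\begin{equation}\label{eq:lead}
 \frac{\cM_j(\fl)}{C(3\log C)^{j+r}}\longrightarrow
 \int_\cT z(\fl)\big(F(z)+(-1)^j\epsilon_0z(\fn)\overline{F(z)}\big)\,dz .
\end{equation}
By Lemma \ref{lem:count}, it suffices to show that $F+\epsilon_0z(\fn)\bar F$ is not identically
zero.

If $r=1$, take $j=-1$ in \eqref{eq:lead}. The left side is zero for every $\fl$, so
$\epsilon_0z(\fn)\bar F=F$. The function in question is then $2F$.

If $r=0$, we claim that $\Pi^\sigma\not\simeq\widetilde\Pi$. Let $\xi$ be a unitary Hecke
character extending $\chi_K$ and unramified outside $q$. Then
\[
 L^q(s,\Pi\times\Pi^\sigma)=L^q(s,\As\,\Pi)\,L^q(s,\As(\Pi\otimes\xi)).
\]
The last factor has no pole at $s=1$, because $\omega\xi^3$ is non-trivial on $\A_\Q^\times$. So
the left side has no pole there, which proves the claim.

By a theorem of Ramakrishnan \cite{Ram}, a cuspidal representation of $\GL_n(\A_K)$ is
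determined by its components at almost all split primes. Hence there is a split prime
$p=\fp\bar\fp$, prime to $\fn$, at which the multisets $\{a_i(\fp)\}$ and
$\{\overline{a_i(\bar\fp)}\}$ differ. Enlarge $q$ so that $p\mid q$.

View $z(\fn)\bar F/F$ as a rational function of $z(\fp)=z(\bar\fp)^{-1}$, with the other
coordinates fixed. Outside the unit circle, its numerator vanishes at the points
$p^{1/2}/a_i(\fp)$ and its denominator at the points $p^{1/2}/\overline{a_i(\bar\fp)}$. These do
not all cancel, so the function is not constant. Hence $F+\epsilon_0z(\fn)\bar F$ is not
identically zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derivative}]
Here $r=0$ and $\chi_\Pi\ne\chi_0$. Proposition \ref{prop:moment} gives
\[
 \cM_1(\fl)=3\cA B_{\Pi,\fl}(\tfrac12)\,C\log C+O(C).
\]
Choose $\fl$ with $B_{\Pi,\fl}(\frac12)\neq0$. By Lemma \ref{lem:count}, we have
$\Lambda'(\frac12,\Pi\otimes\psi)\ne0$ for $\gg C^{1-\eps}$ characters $\psi$.

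Since $\widetilde\Pi\otimes\bar\psi\simeq(\Pi\otimes\psi)^\sigma$, the two completed
$L$-functions in \eqref{eq:FE} coincide. So $\Lambda(s,\Pi\otimes\psi)$ is either even or odd
about $s=\frac12$. If its derivative there is non-zero, it is odd, and the zero at $s=\frac12$
is simple.
\end{proof}

\end{document}
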